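\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newenvironment{claim}{\par\medskip\noindent\underline{Claim:}\space}{\par\medskip}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Confdim}{Confdim}
\def\G{\Gamma}
\def\Z{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\sT{\mathsf{T}}
\def\sF{\mathsf{F}}
\def\sB{\mathsf{B}}

\title{Leighton's Theorem beyond quasitrees:\\ conformal dimension and special cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
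Bridson and Shepherd proved that any two uniform lattices in the automorphism group of a locally finite quasitree are commensurable up to conjugacy. We extend their theorem, in its symmetry-restricted form, to all hyperbolic graphs for which one of the lattices has a finite hierarchy over virtually cyclic subgroups. For virtually torsion-free lattices, this means that the boundary has conformal dimension at most $1$. We show that the theorem is false in conformal dimension $2$. We also disprove a conjecture of Haglund, by constructing two compact special cube complexes with the same universal cover whose fundamental groups are hyperbolic and not abstractly commensurable.
\end{abstract}

\section{Introduction}

Two finite connected graphs with the same universal cover have a common finite cover. This is Leighton's Theorem \cite{leighton}. In the language of Bass and Kulkarni \cite{BK}, it says that any two uniform lattices $\G_1,\G_2$ in the automorphism group of a locally finite tree are \emph{commensurable up to conjugacy}: for some automorphism $g$, the intersection of $\G_1^g:=g^{-1}\G_1g$ with $\G_2$ has finite index in both. One would like to know which other spaces have this property, not least because it supplies the last step in many proofs of quasi-isometric rigidity. It holds for trees with fins \cite{fins}, for the buildings of hyperbolic graph products of finite groups \cite{haglund,shep-build}, and for certain Davis complexes \cite{regular}. It fails for products of trees \cite{wise-thesis,BM} and for certain Baumslag--Solitar complexes \cite{DK,forester}.

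Bridson and Shepherd \cite[Theorem 1.2]{BS} proved that it holds for every locally finite graph quasi-isometric to a tree, with the control on the conjugator that was obtained for trees in \cite{twogen}. Their theorem assumes nothing about the local structure of the graph. Our purpose is to see how far results of this kind extend among hyperbolic graphs. A convenient scale is the (Ahlfors regular) conformal dimension of the boundary, on which quasitrees with a uniform lattice occupy the value $0$. We shall prove that the theorem persists in dimension $1$, that it fails in dimension $2$, and that it fails even for special cube complexes.

Our graphs are connected, locally finite and simplicial; the last condition can be arranged by subdividing. A \emph{uniform lattice} in $\Aut(X)$ is a subgroup that acts properly and cocompactly on $X$. We start with the limitation.

\begin{thm}\label{t:two}
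There is a hyperbolic graph $X$ with $\Confdim\partial X=2$ such that $\Aut(X)$ contains two isomorphic torsion-free uniform lattices that are not commensurable up to conjugacy.
\end{thm}

To state the positive result, let $\cC_0$ be the class of finite groups. Let $\cC_{n+1}$ consist of the groups that have a finite-index subgroup splitting as a finite graph of groups with vertex groups in $\cC_n$ and edge groups finite or two-ended. Put $\cC=\bigcup_n\cC_n$. The hyperbolic groups in $\cC$ include the virtually free groups, the hyperbolic surface groups, the hyperbolic graphs of free groups with cyclic edge groups, and the hyperbolic limit groups. By work of Carrasco and Mackay \cite[Theorem 1.1, Corollary 1.2]{CM}, a virtually torsion-free hyperbolic group lies in $\cC$ if and only if its boundary has conformal dimension at most $1$. As in \cite{BS}, for $H<\Aut(X)$ we write $\mathscr{S}_R(H,X)$ for the group of automorphisms that agree on each ball of radius $R$ with some element of $H$.

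\begin{thm}\label{t:main}
Let $X$ be a hyperbolic graph, let $H<\Aut(X)$, and let $\G_1,\G_2<H$ be uniform lattices in $\Aut(X)$. Suppose that $\G_1\in\cC$. Then, for every $R\in\mathbb{N}$, the elements $g\in\mathscr{S}_R(H,X)$ such that $\G_1^g$ is commensurable to $\G_2$ form a dense subset of $\mathscr{S}_R(H,X)$.

In particular, this holds whenever $\Confdim\partial X\le1$ and $\G_1$ is virtually torsion-free.
\end{thm}

The theorem of Bridson and Shepherd is the existence of $g$ when $\G_1$ is virtually free. Theorem \ref{t:main} implies that two finite simplicial complexes with a common universal cover have a common finite cover as soon as one fundamental group is a hyperbolic group in $\cC$ (Corollary \ref{c:complexes}). This appears to be new even for surface groups. Taking $\G_1=\G_2$ shows that commensurators are dense.

For some groups in $\cC$, \emph{abstract} commensurability follows from theorems of Stark--Woodhouse \cite{StW}, Shepherd--Woodhouse \cite{ShW} and Margolis--Shepherd--Stark--Woodhouse \cite{MSSW}. Those proofs pass to a model space whose vertex spaces are trees with fins or have discrete automorphism groups. Like them, we glue finite covers of vertex spaces, and we take the weights from Haar measure, an idea of Woodhouse \cite{fins} that also appears in \cite{twogen} and \cite[Section 6]{BS}. The new difficulty is that on an arbitrary graph the stabiliser of an edge space can act on it non-discretely, so that there are infinitely many gluing conditions. We remove this difficulty by passing to a smaller group with the same local actions (Proposition \ref{p:periodic}).

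Haglund \cite{haglund} conjectured that two compact special cube complexes with isomorphic universal covers have a common finite cover; see the introduction of \cite{regular}. Our last theorem disproves this in a strong way.

\begin{thm}\label{t:special}
There are two compact special cube complexes of dimension $3$ with isomorphic universal covers, whose fundamental groups are hyperbolic and not abstractly commensurable.
\end{thm}

The introduction of \cite{MSSW} raises the possibility that incommensurable hyperbolic groups with a common model geometry arise only from symmetric spaces. A lack of finite quotients is one known source of incommensurable lattices \cite[Example 10.14]{MSSW}, and a hyperbolic group that is not residually finite has recently been announced \cite{nonRF}. The groups in Theorem \ref{t:special}, by contrast, are linear and their quasiconvex subgroups are separable.

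We do not know what happens when the conformal dimension lies strictly between $1$ and $2$.

The three theorems are proved in Sections \ref{s:two}, \ref{s:one} and \ref{s:special} respectively. Section \ref{s:special} builds on Section \ref{s:two}, while Section \ref{s:one} is independent of both.

\section{Leighton's Theorem fails in conformal dimension two}\label{s:two}

The obstruction will be a system of linear equations on a group that has solutions but no periodic solution.

\subsection{Parity systems}

\begin{defn}
A \emph{parity system} on a group $\G$ is a finite list of pairs $(S_j,\varepsilon_j)$, where $S_j\subset\G$ is finite, $|S_j|\ge2$ and $\varepsilon_j\in\Z/2$. A \emph{solution} is a map $x:\G\to\Z/2$ such that
$$\sum_{s\in S_j}x(\gamma s)=\varepsilon_j\qquad\text{for all $j$ and all $\gamma\in\G$.}$$
The system is \emph{aperiodic} if it has a solution, but no solution is invariant under left multiplication by a finite-index subgroup.
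\end{defn}

The middle equation in the next proof is Ledrappier's rule \cite{ledrappier}.

\begin{lemma}\label{l:aperiodic}
Let $\varphi:\G_0\to\Z$ be an epimorphism with finitely generated kernel, and let $c_1,\dots,c_4\in\varphi^{-1}(1)$. Then there is an aperiodic parity system on
\begin{equation}\label{e:hnn}
\G=\langle\G_0,a,b\mid c_1a=ac_2,\ c_3b=bc_4\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Put $t=c_1$ and consider the equations
$$x(\gamma s)=x(\gamma),\qquad x(\gamma a)=x(\gamma)+x(\gamma t),\qquad x(\gamma b)=x(\gamma)+1,$$
where $s$ runs over a finite set of non-trivial generators of $\ker\varphi$. For $y:\Z\to\Z/2$ put $\nabla y(n)=y(n)+y(n+1)$. The operator $\nabla$ is surjective. So, working outwards in the Cayley tree of the free group $F(a,b)$, we can choose sequences $y_u$ with $y_{ua}=\nabla y_u$ and $y_{ub}=y_u+1$ for all $u\in F(a,b)$. The map $\varphi$ extends to a homomorphism $\G\to F(a,b)\times\Z$, and composing it with $(u,n)\mapsto y_u(n)$ gives a solution.

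Now let $x$ be any solution, and put $y_\gamma(n)=x(\gamma t^n)$. The first equation gives $x(\gamma h)=y_\gamma(\varphi(h))$ for all $h\in\G_0$. Hence
$$y_{\gamma a}(n)=x(\gamma ac_2^n)=x(\gamma c_1^na)=\nabla y_\gamma(n),\qquad
y_{\gamma b}(n)=x(\gamma bc_4^n)=x(\gamma c_3^nb)=y_\gamma(n)+1.$$
If $x$ were invariant under a finite-index subgroup, the set $\{y_\gamma\mid\gamma\in\G\}$ would be finite. As $\nabla$ maps this set onto itself, it would be injective on it. But $y_\gamma$ and $y_{\gamma b}$ are distinct and have the same image.
\end{proof}

Taking $\G_0=\Z$ gives an aperiodic system on $F_2\times\Z$.

\begin{lemma}\label{l:inherit}
If $Q$ has an aperiodic parity system, then so does every group that contains $Q$, and so does every group that maps onto $Q$ with finitely generated kernel.
\end{lemma}

\begin{proof}
In the first case use the same system. It can be solved on each left coset of $Q$, and a periodic solution would restrict to a periodic solution on $Q$. In the second case lift each $S_j$ bijectively, and add the equations $x(\gamma s)=x(\gamma)$ for finitely many non-trivial generators $s$ of the kernel. The solutions are then exactly the pullbacks of the solutions on $Q$.
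\end{proof}

\subsection{From parity systems to colourings}

We encode a parity system using the standard reduction of satisfiability to $3$-colourability \cite{GJS}. Comparing the graph of a system with the graph of its homogeneous version is an idea of Cai, F\"urer and Immerman \cite{CFI}. All colourings are proper vertex colourings.

\begin{prop}\label{p:colour}
Let $\G$ be a finitely generated group with an aperiodic parity system. There is a graph $N$ with two free cocompact actions $\rho_1,\rho_2$ of $\G$, and a map $\pi:V(N)\to\G$ that is equivariant for both, such that:
\begin{enumerate}[(1)]
\item some $3$-colouring of $N$ is invariant under $\rho_1(\G)$;
\item no $3$-colouring of $N$ is invariant under a finite-index subgroup of $\rho_2(\G)$.
\end{enumerate}
In particular, $\rho_1(\G)$ and $\rho_2(\G)$ are not commensurable up to conjugacy in $\Aut(N)$.
\end{prop}

\begin{proof}
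We build a graph $N^\varepsilon$ from the system $(S_j,\varepsilon_j)$. For each $\gamma\in\G$ take a triangle $\sT_\gamma,\sF_\gamma,\sB_\gamma$. For each $s\neq1$ in a finite generating set, join each vertex of this triangle to the two differently named vertices of the triangle at $\gamma s$. In any $3$-colouring all these triangles are coloured alike, so we may call the colours $\sT,\sF,\sB$. Add vertices $(\gamma,0),(\gamma,1)$ forming a triangle with $\sB_\gamma$. Colouring these vertices amounts to choosing a map $x:\G\to\Z/2$, where $(\gamma,x(\gamma))$ has colour $\sT$ and its partner has colour $\sF$.

Enumerate $S_j=\{s_1,\dots,s_m\}$. For each $\gamma$ and each $\beta:S_j\to\Z/2$ with $\sum_i\beta(s_i)\ne\varepsilon_j$, attach the following gadget to the vertices $y_i=(\gamma s_i,\beta(s_i)+1)$. Put $w_1=y_1$. For $2\le i\le m$ add a triangle $p_i,q_i,w_i$ and edges $p_iw_{i-1}$, $q_iy_i$ and $w_i\sB_\gamma$. Finally join $w_m$ to $\sF_\gamma$. If $w_{i-1}$ and $y_i$ both have colour $\sF$ then so must $w_i$, and otherwise $w_i$ can be given colour $\sT$. So the gadget can be coloured if and only if $x(\gamma s_i)\ne\beta(s_i)$ for some $i$. Thus $x$ extends to a colouring of $N^\varepsilon$ if and only if it is a solution.

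Left multiplication gives a free cocompact action of $\G$ on $N^\varepsilon$. Let $\pi$ record the index $\gamma$ of a vertex. Aperiodicity gives (2) for this action. Let $N^0$ be the graph built in the same way from the system $(S_j,0)$. The zero solution extends to a $\G$-invariant colouring of $N^0$.

Choose a solution $x_0$ of the original system. There is an isomorphism $N^0\to N^\varepsilon$ that preserves $\sT_\gamma,\sF_\gamma,\sB_\gamma$, sends $(\gamma,i)$ to $(\gamma,i+x_0(\gamma))$, and sends the gadget $(\gamma,j,\beta)$ to the gadget $(\gamma,j,\beta+x_0(\gamma\,\cdot))$. It commutes with $\pi$, and we use it to regard both actions as actions on one graph $N$.
\end{proof}

By Lemma \ref{l:inherit}, the proposition applies to every finitely generated group containing $F_2\times\Z$.

\subsection{Proof of Theorem \ref{t:two}}

Let $\G_0$ be the fundamental group of a closed hyperbolic $3$-manifold that fibres over the circle and has first Betti number at least $2$, such as the mapping torus of a pseudo-Anosov map in the Torelli group. Let $\varphi:\G_0\to\Z$ come from the fibration, and choose $c_1,\dots,c_4\in\varphi^{-1}(1)$ with distinct images in $H_1(\G_0)$. These elements are not proper powers, and none is conjugate to another or to the inverse of another. So the torsion-free group $\G$ in (\ref{e:hnn}) is hyperbolic \cite{BF}.

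By \cite[Theorem 1.1]{CM}, if a hyperbolic group that is not virtually free splits over two-ended subgroups, then its conformal dimension is the maximum of $1$ and the conformal dimensions of the vertex groups. Hence $\Confdim\partial\G=2$. Now apply Lemma \ref{l:aperiodic} and Proposition \ref{p:colour}. \qed

\section{Leighton's Theorem in conformal dimension one}\label{s:one}

We use two facts about $\cC$. First, each $\cC_n$ is closed under passing to finitely generated subgroups. This follows by induction from Bass--Serre theory, since a finitely generated group that splits over finitely generated subgroups has finitely generated vertex groups. Second, when a hyperbolic group splits over finite or two-ended subgroups, the vertex groups are quasiconvex \cite[Proposition 1.2]{bowditch}. So a hyperbolic group in $\cC$ has a virtual quasiconvex hierarchy, and it is virtually compact special by Wise's theorem \cite[Theorem 13.3]{wise-book}. It is therefore virtually torsion-free, and its quasiconvex subgroups are separable \cite{HW}.

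In this section we identify a graph with its vertex set and regard subsets as induced subgraphs. We write $\Fix(A)$ for the pointwise stabiliser of $A$ in the group under discussion. If $X$ is hyperbolic then $\overline X=X\cup\partial X$ is compact and metrisable, and $(a|b)_x$ denotes the Gromov product. Recall that a cocompact lattice in a locally compact group meets every open subgroup in a cocompact lattice.

\subsection{Locally determined, flexible and balanced groups}

The induction requires a statement stronger than Theorem \ref{t:main}. It involves three properties.

\begin{defn}
A group $G<\Aut(X)$ is \emph{locally determined}, with radius $R$, if every map $X\to X$ that agrees on each $R$-ball with an element of $G$ belongs to $G$.
\end{defn}

Such a group is closed, and its open subgroups are locally determined. The next lemma adapts Kitchens' proof that group shifts over $\Z$ have finite type \cite{kitchens}.

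\begin{lemma}\label{l:twoended}
If $Y$ is a finite or two-ended graph, then every closed subgroup $G<\Aut(Y)$ that contains a uniform lattice is locally determined.
\end{lemma}

\begin{proof}
The finite case is trivial. Otherwise choose $\tau\in G$ and a finite set $F$ with $Y=\bigcup_{i\in\Z}\tau^iF$, and put $Y[a,b]=\bigcup_{a\le i\le b}\tau^iF$. The finite sets $\{g|_{\tau F}: g\in\Fix(Y[-n,0])\}$ decrease with $n$, so they are constant for $n\ge m$, say. By compactness, the constant value is also the value for $n=\infty$.

Suppose that $f$ agrees with an element of $G$ on each set $Y[b-m,b+1]$. Assume inductively that $f=g\in G$ on $Y[a,b]$, where $b\ge a+m$, and let $f=h\in G$ on $Y[b-m,b+1]$. Then $g^{-1}h$ fixes $Y[b-m,b]$, so it agrees on $\tau^{b+1}F$ with some $k\in\Fix(Y[-\infty,b])$. Thus $f=gk$ on $Y[a,b+1]$. It follows that $f$ agrees with an element of $G$ on every finite set, and compactness gives $f\in G$.
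\end{proof}

The second property is a weak form of Tits' independence property \cite{tits}.

\begin{defn}
Let $X$ be hyperbolic. A closed cocompact group $G<\Aut(X)$ is \emph{flexible} if the following holds whenever $A,B\subset X$ have disjoint limit sets. For every sequence $g_n\to1$ in $G$ there is a sequence $f_n\to1$ in $G$ such that, for all large $n$, we have $f_n=1$ on $A$ and $f_n=g_n$ on $B$.
\end{defn}

\begin{lemma}\label{l:flex}
Let $G$ be flexible.
\begin{enumerate}[(1)]
\item If $A,B,B'$ have pairwise disjoint limit sets and $g_n,g_n'\to1$, then there is a sequence $f_n\to1$ that eventually agrees with $1$ on $A$, with $g_n$ on $B$ and with $g'_n$ on $B'$.
\item For every $C$ there is $D$ with the following property. If $(a|b)_x\le C$ for all $a\in A$ and $b\in B$, and $g,h\in G$ agree on $B_D(x)$, then some element of $G$ agrees with $g$ on $A$ and with $h$ on $B$.
\end{enumerate}
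\end{lemma}

\begin{proof}
(1) Apply the definition to $A,B,g_n$ to get $f_n'$, and then to $A\cup B,B',(f_n')^{-1}g'_n$ to get $f''_n$. Put $f_n=f'_nf''_n$.

(2) Suppose that $A_n,B_n,x_n,g_n,h_n$ is a counterexample for $D=n$. We may assume that $g_n=1$ and, after translating and passing to a subsequence, that $x_n$ is constant. Then $h_n\to1$. We may also assume that the closures of $A_n$ and $B_n$ converge to compact sets $A_\infty,B_\infty\subset\overline X$ in the Hausdorff topology. The bound on Gromov products shows that $A_\infty\cap B_\infty\cap\partial X=\emptyset$. Choose closed neighbourhoods of $A_\infty$ and $B_\infty$ that still have no common point in $\partial X$. They eventually contain $A_n$ and $B_n$, so flexibility gives a contradiction.
\end{proof}

The third property is a quantitative form of Leighton's Theorem. A probability measure is \emph{$\G$-periodic} if it is $\G$-invariant and has finite support.

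\begin{defn}
Let $\G,\Delta$ be cocompact lattices in a totally disconnected locally compact group $G$, and let $\mu$ be the $G$-invariant probability measure on $\Omega=G/\Delta$. The pair $(\G,\Delta)$ is \emph{balanced} if, for every compact open subgroup $U<G$, some $\G$-periodic measure on $\Omega$ has the same image as $\mu$ in the finite set $U\backslash\Omega$. We call $G$ \emph{balanced} if all such pairs are.
\end{defn}

The $\G$-orbit of $g\Delta$ is finite if and only if $\G^g$ is commensurable to $\Delta$. Since every $U$-orbit has positive measure, we obtain:
\begin{equation}\label{e:dense}
\text{if $G$ is balanced, then $\{g\in G\mid \G^g\text{ is commensurable to }\Delta\}$ is dense in $G$.}
\end{equation}

\begin{lemma}\label{l:bal}
Let $G,\G,\Delta,\Omega,\mu$ be as above.
\begin{enumerate}[(1)]
\item If $\G'<\G$ and $\Delta'<\Delta$ have finite index and $(\G',\Delta')$ is balanced, then so is $(\G,\Delta)$.
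\item Let $K<U<O<G$, with $U$ compact and open, and $K$ closed and normal in $O$. If $O/K$ is balanced, then some $(\G\cap O)$-periodic measure on $K\backslash\Omega$ has the same image as $\mu$ in $U\backslash\Omega$.
\item If an open subgroup of finite index is balanced, then so is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\G=\bigsqcup_i\gamma_i\G'$. Take a $\G'$-periodic measure on $G/\Delta'$ for the subgroup $\bigcap_i\gamma_i^{-1}U\gamma_i$, push it to $\Omega$, and average its translates by the $\gamma_i$.

(2) The space $\Omega$ is a finite union of open $O$-orbits. Modulo $K$, each is the quotient of $O/K$ by a cocompact lattice, and $\mu$ induces a multiple of the invariant measure on it. Choose a periodic measure on each and take the corresponding convex combination.

(3) This follows from (2), with $K=1$, and (1).
\end{proof}

Call a hyperbolic graph $X$ \emph{good} if every uniform lattice in $\Aut(X)$ belongs to $\cC$, and every locally determined subgroup of $\Aut(X)$ that contains a uniform lattice is flexible and balanced. Finite graphs are good. We shall prove the following.

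\begin{thm}\label{t:good}
If a group in $\cC$ acts properly and cocompactly on a hyperbolic graph $X$, then $X$ is good.
\end{thm}

\subsection{Cutting $X$ along a tree}\label{ss:cut}

Let $X$ be a hyperbolic graph such that $\Aut(X)$ contains a uniform lattice. Suppose that an open finite-index subgroup $G^*<\Aut(X)$ acts on a tree $T$, not a point, without inversions, with open stabilisers and with finitely many orbits of edges.

Vertex stabilisers of $X$ are compact, so they have finite orbits in $T$. We can therefore choose, $G^*$-equivariantly, finite subtrees $\Psi(x)$ for $x\in X$ that cover $T$ and satisfy $\Psi(x)\cap\Psi(y)\ne\emptyset$ for adjacent $x,y$. Given an integer $r$, define the \emph{vertex space} $X_v$ to be the $r$-neighbourhood of $\{x\mid v\in\Psi(x)\}$, and the \emph{edge space} $X_e$ to be the $r$-neighbourhood of $\{x\mid e\subset\Psi(x)\}$.

The vertices and edges of $T$ whose spaces contain $x$ form the finite subtree $\bigcup_{y\in B_r(x)}\Psi(y)$. In particular, $X_e=X_v\cap X_w$ for $e=vw$. Every $r$-ball lies in a vertex space. For any uniform lattice $\G<G^*$, the stabilisers $\G_v$ and $\G_e$ act cocompactly on $X_v$ and $X_e$.

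We assume that, for some such lattice, the groups $\G_e$ are finite or two-ended. Then the $\G_v$ are quasiconvex. We always take $r$ large enough that the spaces $X_v$ and $X_e$ are connected, and that each $X_e$ contains a finite set $F_e$ whose pointwise stabiliser in $G^*$ fixes $e$. Thus the $X_v$ are hyperbolic and quasi-isometrically embedded, and the $X_e$ are finite or two-ended.

\begin{prop}\label{p:step}
Suppose that the vertex spaces are good for all large $r$. If some edge space is infinite, suppose also that Theorem \ref{t:good} holds for two-ended graphs. Then $X$ is good.
\end{prop}

The proof occupies this subsection and the next two. Let $\G<G^*$ be any uniform lattice. Its edge stabilisers are finite or two-ended, and for large $r$ each $\G_v$ embeds as a uniform lattice in $\Aut(X_v)$. So $\G\in\cC$, and it follows that every uniform lattice in $\Aut(X)$ lies in $\cC$.

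Now let $G$ be locally determined with radius $R$ and contain a uniform lattice. Flexibility and balance both pass to $G$ from $G\cap G^*$, so we assume that $G<G^*$. Take $r\ge R$, and put $K_v=\Fix(X_v)$ and $K_e=\Fix(X_e)$. If $v$ is an endpoint of $e$ then $K_v<K_e<G_e<G_v$. As every $R$-ball lies in a vertex space, we can glue automorphisms:
\begin{equation}\label{e:glue}
\begin{gathered}
\text{if elements $g_v\in G$ satisfy $g_v=g_w$ on $X_e$ for every edge $e=vw$,}\\
\text{then there is $g\in G$ with $g=g_v$ on $X_v$ for every $v$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{l:vertex}
The group $G_v/K_v<\Aut(X_v)$ is locally determined. Hence it is flexible and balanced when $r$ is large.
\end{lemma}

\begin{proof}
Let $f:X_v\to X_v$ agree with some $g_x\in G_v$ on the $\ell$-ball of $X_v$ about each point $x$, where $\ell$ is large. Let $e$ be an edge at $v$. For adjacent $x,y\in X_e$, the element $g_x^{-1}g_y$ fixes an $(\ell-1)$-ball of $X_e$. This ball contains a $G_e$-translate of $F_e$, so $g_x^{-1}g_y\in G_e$. Fix $x_0\in X_e$. Since $X_e$ is connected, $g_{x_0}^{-1}f$ agrees with an element of $G_e$ on each $\ell$-ball of $X_e$. The image of $G_e$ in $\Aut(X_e)$ is closed, because the action is proper. So Lemma \ref{l:twoended} shows that $f$ agrees on all of $X_e$ with some $g_e\in G$. One value of $\ell$ serves for all $e$, as there are finitely many orbits of edges.

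Extend $f$ to $X$ by using $g_e$ on all the vertex spaces that $e$ separates from $v$. The extension agrees with an element of $G$ on each $R$-ball, so it lies in $G$. It agrees with $g_{x_0}$ on a translate of $F_e$, so it lies in $G_v$.
\end{proof}

\begin{lemma}\label{l:Gflex}
$G$ is flexible.
\end{lemma}

\begin{proof}
Let $A,B$ and $g_n\to1$ be given. Finite sets can be ignored, so we assume that $A$ and $B$ have disjoint closures in $\overline X$. Let $E\subset\partial X$ be the countable set of limit points of edge spaces. Fix a metric on $\overline X$, and choose $\epsilon>0$ so that the closed $\epsilon$-neighbourhoods $A^+,B^+$ of $A,B$ are disjoint and their frontiers miss $E$.

Choose a root in $T$. For an edge $e$, let $H_e$ be the union of the vertex spaces that $e$ separates from the root. A path can leave $H_e$ only through $X_e$, so the sets $H_e$ are uniformly quasiconvex. Each point of $X$ lies in only finitely many of them. Hence there is a finite subtree $T_0$, containing the root, such that $H_e$ has diameter less than $\epsilon$ in $\overline X$ for every edge $e$ outside $T_0$.

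Working away from the root, we choose sequences $f_{w,n}\to1$ in $G$ for the vertices $w\in T_0$. For large $n$ we require that
$$f_{w,n}=1\text{ on }X_w\cap A^+,\qquad f_{w,n}=g_n\text{ on }X_w\cap B^+,\qquad f_{w,n}=f_{v,n}\text{ on }X_e\smallsetminus(A^+\cup B^+),$$
where $e=vw$ is the edge from $w$ towards the root, if there is one. The three sets have pairwise disjoint limit sets, by the choice of $\epsilon$. The sequences $g_n$ and $f_{v,n}$ eventually lie in the open subgroup $G_w$. So Lemma \ref{l:flex}(1) gives a suitable sequence in $G_w/K_w$, which we lift to a sequence tending to $1$ in $G_w$. Note that $f_{w,n}=f_{v,n}$ on the whole of $X_e$.

Let $e$ be an edge that leaves $T_0$ at $v$. On the vertex spaces beyond $e$, use $1$ if $H_e$ meets $A$, use $g_n$ if $H_e$ meets $B$, and use $f_{v,n}$ otherwise. This agrees with $f_{v,n}$ on $X_e$, because $X_e\subset A^+$ in the first case and $X_e\subset B^+$ in the second. By (\ref{e:glue}) we obtain $f_n\in G$ with $f_n=1$ on $A$ and $f_n=g_n$ on $B$. All the sequences used tend to $1$, so $f_n\to1$.
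\end{proof}

\subsection{Making the edge spaces periodic}

The following is the key step. It makes edge stabilisers act discretely on edge spaces while retaining any prescribed amount of the local action of $G$.

\begin{prop}\label{p:periodic}
Let $\G,\Delta<G$ be torsion-free uniform lattices and let $U<G$ be a compact open subgroup. There is a locally determined subgroup $G'<G$, containing $\G$ and a $G$-conjugate of $\Delta$, such that $G=G'U$ and $G'\cap K_e$ is open in $G'$ for every edge $e$.
\end{prop}

\begin{proof}
If $X_e$ is finite then $K_e$ is already open, and if all edge spaces are finite we take $G'=G$. Otherwise let $\cP$ be the set of pairs of points in $\partial X$ that occur as limit sets of edge spaces. For $p\in\cP$, let $Y_p$ be a neighbourhood of the union of the geodesics with endpoints $p$. We use one radius for all $p$, large enough that $Y_p$ is connected and contains each $X_e$ with limit set $p$.

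The stabiliser $G_p$ is open, since it contains some $G_e$. The groups $\G\cap G_p$ and $\Delta\cap G_p$ are infinite cyclic, and they act freely and cocompactly on $Y_p$. Each lattice has finitely many orbits of pairs $(p,x)$ with $x\in Y_p$. So the $Y_p$ form a locally finite, uniformly quasiconvex family. Distinct pairs in $\cP$ are disjoint, being the fixed sets of distinct maximal cyclic subgroups of $\G$. It follows that, for each $s$, the $s$-neighbourhoods of distinct $Y_p$ meet in sets of uniformly bounded diameter.

For a sufficiently divisible integer $m$, let $\G[p]$ be the unique subgroup of $\G\cap G_p$ with exactly $m$ orbits on $Y_p$. We regard $\G[p]$ as a group of automorphisms \emph{of $Y_p$}. Define $\Delta[p]$ likewise. Say that $g\in G$ is \emph{aligned at $p$} if
$$g\,\Delta[p]\,g^{-1}=\G[gp]\quad\text{in }\Aut(Y_{gp}).$$
This depends only on $g|_{Y_p}$, and it remains true if $m$ is replaced by a multiple.

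\begin{claim}
Given $D$, one can choose $m$ so that, for all $p\in\cP$, $x\in Y_p$ and $g\in G$, some element of $G$ is aligned at $p$ and agrees with $g$ on $B_D(x)$.
\end{claim}

Up to the action of $\Delta$ on the source and $\G$ on the target, there are finitely many triples $(p,x,g|_{B_D(x)})$, so it suffices to treat one. The $D$-neighbourhood of $Y_p$ is two-ended. The group that $G_p$ induces on it is locally determined by Lemma \ref{l:twoended}, hence balanced by hypothesis. By (\ref{e:dense}) there is $u\in G_p$, fixing $B_D(x)$, such that $\G^{gu}\cap G_p$ and $\Delta\cap G_p$ induce commensurable groups on $Y_p$. Then $gu$ is aligned at $p$ for all sufficiently divisible $m$. This proves the claim.

Fix $o\in X$ and $k$ with $\Fix(B_k(o))<U$. Enumerate $\cP$ as $p_1,p_2,\dots$ so that the distance from $o$ to $Y_j:=Y_{p_j}$ is non-decreasing. Let $x_j\in Y_j$ be a closest point to $o$, and put $A_j=B_k(o)\cup Y_1\cup\dots\cup Y_{j-1}$.

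\begin{claim}
There is $C$ such that $(a|b)_{x_j}\le C$ for all $j$, all $a\in A_j$ and all $b\in Y_j$.
\end{claim}

Write $x=x_j$. The constants below are independent of $j,a,b$. Since $Y_j$ is quasiconvex, each $y\in[x,b]$ satisfies $d(o,y)\ge d(o,x)+d(x,y)-O(1)$. If $d(o,c)\le d(o,x)+k$, then each $y\in[x,c]$ satisfies $d(o,y)\le d(o,x)+O(1)$. So $(c|b)_x\le C_1$ for all such $c$, and this covers the points of $B_k(o)$ and the points $x_i$ with $i<j$.

Now let $a\in Y_i$ with $i<j$. With $\delta$ the hyperbolicity constant, we have
$$C_1\ge(x_i|b)_x\ge\min\{(x_i|a)_x,(a|b)_x\}-\delta.$$
So either $(a|b)_x\le C_1+\delta$, or $x$ is uniformly close to $[x_i,a]$ and hence to $Y_i$. In the latter case, the initial segment of $[x,a]$ of length $(a|b)_x$ is uniformly close to both $Y_i$ and $Y_j$, so its length is bounded. This proves the claim.

Take $D$ from Lemma \ref{l:flex}(2) for this $C$, and then $m$ from the first claim. Start with any $g_0\in G$. Given $g_{j-1}$, choose an element that is aligned at $p_j$ and agrees with $g_{j-1}$ on $B_D(x_j)$. Lemma \ref{l:flex}(2) provides $g_j\in G$ that agrees with this element on $Y_j$ and with $g_{j-1}$ on $A_j$. A subsequence of $(g_j)$ converges to an element of $g_0U$ that is aligned at every $p$.

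In particular, some $g\in U$ is aligned everywhere. Define
$$G'=\{h\in G\mid h\,\G[p]\,h^{-1}=\G[hp]\text{ for all }p\in\cP\}.$$
This group contains $\G$ and $g\Delta g^{-1}$. The everywhere aligned elements form the coset $G'g$, which we have shown meets every coset $g_0U$. Hence $G=G'gU=G'U$.

An element of $G'\cap G_p$ conjugates a generator $\tau$ of $\G[p]$ to $\tau^{\pm1}$. If it fixes $F\cup\tau F$, where $F$ is a finite set of orbit representatives in $Y_p$, then it commutes with $\tau$ and fixes all of $Y_p$. So $G'\cap K_e$ is open in $G'$ whenever $X_e\subset Y_p$.

Finally, suppose that $f$ agrees with an element of $G'$ on each ball of some large radius. Then $f\in G$. Let $\tau$ and $\tau'$ generate $\G[p]$ and $\G[fp]$. The displacement of $\tau$ on $Y_p$ is bounded independently of $p$, and an element that agrees with $f$ on a large ball centred in $Y_p$ sends $p$ to $fp$. Hence each $x\in Y_p$ has a sign such that $f\tau=(\tau')^{\pm1}f$ at $x$ and at its neighbours in $Y_p$. The sign is constant, because $Y_p$ is connected and $(\tau')^2$ has no fixed point. Thus $f\in G'$.
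\end{proof}

\subsection{Gluing periodic measures}

The next lemma completes the proof of Proposition \ref{p:step}.

\begin{lemma}
$G$ is balanced.
\end{lemma}

\begin{proof}
Let $\G,\Delta$ and $U$ be given. Both lattices lie in $\cC$, so by Lemma \ref{l:bal}(1) we may assume that they are torsion-free. Fix a vertex $v_0$ of $T$ and take $r$ so large that $K_{v_0}<U$. Let $G'$ be given by Proposition \ref{p:periodic}. Conjugating $\Delta$ does not change the $G$-space $\Omega=G/\Delta$, so we assume that $\Delta<G'$. Let $\mu'$ be the $G'$-invariant probability measure on $\Omega'=G'/\Delta\subset\Omega$.

Compact subgroups act freely on $\Omega$, and $G$ and $G'$ are unimodular. So all $U$-orbits have the same $\mu$-measure, and all orbits in $\Omega'$ of a compact open subgroup of $G'$ have the same $\mu'$-measure. Since $G=UG'$, each $U$-orbit meets $\Omega'$ in exactly one $(U\cap G')$-orbit. Therefore $\mu$ and $\mu'$ have the same image in $U\backslash\Omega$.

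Put $\Omega_v=K_v\backslash\Omega$ and $\Omega_e=K_e\backslash\Omega$. Each $\gamma\in\G$ maps $\Omega_v$ to $\Omega_{\gamma v}$ and $\Omega_e$ to $\Omega_{\gamma e}$. Let $\mu'_e$ be the image of $\mu'$ in $\Omega_e$. As $G'\cap K_e$ is open in $G'$, this measure has finite support and rational weights.

\begin{claim}
There is a $\G$-equivariant family of $\G_v$-periodic measures $\nu_v$ on $\Omega_v$, with rational weights, such that $\nu_v$ projects to $\mu'_e$ for each edge $e$ at $v$, and $\nu_{v_0}$ has the same image as $\mu$ in $U\backslash\Omega$.
\end{claim}

It suffices to treat one vertex $v$ in each $\G$-orbit, using $v_0$ for its own orbit. Let $e_1,\dots,e_q$ represent the $\G_v$-orbits of edges at $v$. Let $U_v=G'\cap K_{e_1}\cap\dots\cap K_{e_q}$, intersected also with $U$ if $v=v_0$. This is a compact open subgroup of $G'_v$.

Apply Lemma \ref{l:vertex} to $G'$, with a larger value of $r$. It gives a closed normal subgroup $K$ of $G'_v$, contained in $K_v$, such that $G'_v/K$ is balanced. By Lemma \ref{l:bal}(2), some $\G_v$-periodic measure on $K\backslash\Omega'$ has the same image as $\mu'$ in $U_v\backslash\Omega'$. Its image $\nu_v$ in $\Omega_v$ has the required projections. The conditions on the finitely many weights of $\nu_v$ are rational linear equations, so they also have a non-negative rational solution. This proves the claim.

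The finite-index subgroups of $\G_v$ are quasiconvex, hence separable in $\G$. So there is a finite-index normal subgroup $\Lambda\lhd\G$ such that each $\Lambda\cap\G_v$ acts trivially on the support of $\nu_v$. For sufficiently divisible $n$, there is a free $\G_v/(\Lambda\cap\G_v)$-set $S_v$ of size $n$ with an equivariant map $S_v\to\Omega_v$ that carries the uniform measure to $\nu_v$. Make this choice for orbit representatives and extend it $\G$-equivariantly.

For $e=vw$, both $S_v$ and $S_w$ are free $\G_e/(\Lambda\cap\G_e)$-sets, and their fibres over each point of $\Omega_e$ have the same size. Hence there is a $\G_e$-equivariant bijection $S_v\to S_w$ that commutes with the maps to $\Omega_e$. Choose these bijections $\G$-equivariantly. Since $T$ is a tree, there are exactly $n$ families $(s_v)\in\prod_vS_v$ whose entries are matched by the bijections, and $\G$ permutes them. Each yields a family of points $K_vg_v\Delta\in\Omega_v$ such that adjacent points have the same image in $\Omega_e$.

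Such a family comes from a unique point of $\Omega$. Indeed, working away from $v_0$, we can multiply the $g_v$ on the right by elements of $\Delta$ to arrange that $K_eg_v=K_eg_w$ for all $e=vw$. By (\ref{e:glue}), some $g\in G$ satisfies $g^{-1}=g_v^{-1}$ on $X_v$ for all $v$, and $g\Delta$ is the desired point. If $h\Delta$ is another, then $h^{-1}=\delta_vg^{-1}$ on $X_v$ for some $\delta_v\in\Delta$. As $\Delta$ acts freely and adjacent vertex spaces meet, all the $\delta_v$ coincide, so $h\Delta=g\Delta$.

We have produced a $\G$-equivariant map from a set of size $n$ to $\Omega$. The image of the uniform measure is $\G$-periodic and projects to $\nu_{v_0}$. It therefore has the same image as $\mu$ in $U\backslash\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

It remains to find splittings that are preserved by $\Aut(X)$, or by a subgroup of finite index.

\begin{proof}[Proof of Theorem \ref{t:good}]
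Let $\G\in\cC_n$ act properly and cocompactly on $X$. Passing to a subgroup of finite index, we assume that $\G$ is a torsion-free subgroup of $\Aut(X)$.

Suppose first that $X$ has more than one end. As $\G$ is finitely presented, $X$ is an accessible graph \cite{dunwoody,TW}. By Kr\"on and M\"oller \cite[Section 3]{KM}, $\Aut(X)$ then acts on a tree with finitely many orbits of edges, compact open edge stabilisers, and compactly generated vertex stabilisers with at most one end. Subdivide the tree to remove inversions. The edge spaces are finite, the vertex spaces are finite or one-ended, and each $\G_v$ lies in $\cC_n$. If $\G$ is free then the vertex spaces are finite, so $X$ is good by Proposition \ref{p:step}. In particular, the theorem holds for two-ended graphs. In general, Proposition \ref{p:step} reduces the theorem for $\cC_n$ to the one-ended case.

We now induct on $n$, the case $n=0$ being trivial. Let $X$ be one-ended. We may assume that $\G$ splits over cyclic subgroups with vertex groups in $\cC_{n-1}$.

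If $\partial X$ is not a circle, let $T$ be Bowditch's canonical JSJ tree for $\G$; see \cite[Theorems 0.1 and 5.28]{bowditch} and \cite[Theorem 9.18]{GL}. Its edge groups are cyclic. Each vertex group is either free (including the cyclic and hanging surface vertices) or elliptic in every cyclic splitting of $\G$. In the latter case it lies in $\cC_{n-1}$. If $T$ is a point we are done by induction, and otherwise all the vertex spaces are good. The tree is constructed from the topology of $\partial X$, each vertex being determined by a closed subset of $\partial X$. So $\Aut(X)$ acts on $T$, and we subdivide if there are inversions. The stabilisers are closed and have countable index, so they are open by Baire's theorem. Proposition \ref{p:step} applies.

If $\partial X$ is a circle, then $\G$ is a closed surface group \cite{tukia,gabai,CJ}, which we may take to be orientable. The kernel $K$ of the action of $\Aut(X)$ on $\partial X$ has bounded orbits in $X$, so it is compact. A compact group of homeomorphisms of the circle is conjugate into $O(2)$, so the profinite vertex stabilisers of $X$ have finite image. Hence $K$ is open, and $G^*=K\G$ is open of finite index in $\Aut(X)$. Through $G^*/K\cong\G$, it acts on the tree dual to an essential simple closed curve. The groups $\G_v$ are free, so Proposition \ref{p:step} applies again.
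\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:good} and (\ref{e:dense}), it is enough to check that $G=\mathscr{S}_R(H,X)$ is locally determined. Since $X$ is hyperbolic, for large $\ell\ge R$ we obtain a simply connected complex by filling all cycles of length at most $\ell$. A map that agrees with an element of $G$ on each $\ell$-ball extends to a covering map from this complex to itself, so it is an automorphism of $X$. It agrees with an element of $H$ on each $R$-ball, so it lies in $G$.
\end{proof}

\begin{cor}\label{c:complexes}
Let $X_1$ and $X_2$ be finite connected simplicial complexes with isomorphic universal covers. If $\pi_1X_1$ is a hyperbolic group in $\cC$, then $X_1$ and $X_2$ have a common finite cover.
\end{cor}

\begin{proof}
Let $X$ be the $1$-skeleton of the universal cover $\tilde X$ and let $H=\Aut(\tilde X)$. Every simplex has its vertices in a $1$-ball, so $\mathscr{S}_1(H,X)=H$. Apply Theorem \ref{t:main} to the two deck groups.
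\end{proof}

\section{Leighton's Theorem fails for special cube complexes}\label{s:special}

The two lattices in Proposition \ref{p:colour} are isomorphic. We shall enlarge them, by a version of Davis' reflection trick \cite{davis}, so that colourings of $N$ can be read from the group structure.

\subsection{The graph $N$ and the complex $L$}

We use the version of the Rips construction in \cite{wise-rips} and \cite[Section 10]{HW}: every finitely presented group is a quotient, with finitely generated kernel, of a hyperbolic group $\G$ that acts freely and cocompactly on a CAT$(0)$ square complex $Z$. Apply this to $F_2\times\Z$. Lemma \ref{l:inherit} and Proposition \ref{p:colour} then give a graph $N$ with actions $\rho_1,\rho_2$ of $\G$. Composing $\pi$ with an orbit map, we regard it as a map $V(N)\to V(Z)$.

We may assume that adjacent vertices of $N$ have equal or adjacent images. To arrange this, choose $\G$-equivariantly an edge path joining each ordered pair of vertices of $Z$. Consider each ordered pair $(u,v)$ of adjacent vertices of $N$ with $\pi(u)\ne\pi(v)$, and let $z_0,\dots,z_m$ be the path from $\pi(u)$ to $\pi(v)$. Put $u_0=u$. For $1\le i\le m$, add a vertex $u_i$ and two adjacent vertices that are both joined to $u_{i-1}$ and $u_i$, and map the three new vertices to $z_i$. Join $u_m$ to $v$. Then delete the old edges $uv$. In a $3$-colouring all the $u_i$ must have the colour of $u$, and invariant colourings of the old graph extend to invariant colourings of the new one. So the conclusions of Proposition \ref{p:colour} still hold.

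Let $\Sigma$ be a closed orientable surface, triangulated with every vertex of valence $7$, that has no essential edge loop of length less than $5$ and has two vertices at distance at least $5$. Such a surface exists because the $(2,3,7)$ triangle group is residually finite. For each $n$, take a connected regular cover of $\Sigma$ with deck group $\mathrm{Sym}(n)$. The fibre over each of the two vertices is a copy of $\mathrm{Sym}(n)$, which we collapse to $\{1,\dots,n\}$ by the map $g\mapsto g(1)$. The resulting complex has a set $\{1,\dots,n\}\times\{0,1\}$ of \emph{marked} vertices, and $\mathrm{Sym}(n)$ acts on it, permuting these in the natural way. Thus to each finite set $I$ we can associate, functorially in bijections, a complex $\sigma(I)$ with marked vertices $I\times\{0,1\}$.

For $u\in V(N)$, let $\sigma_u=\sigma(I)$ where $I$ is the set of neighbours of $u$. Form $L$ from the disjoint union of the $\sigma_u$ by identifying $(v,i)\in\sigma_u$ with $(u,i)\in\sigma_v$ for each edge $uv$ and $i=0,1$. Both $\rho_1$ and $\rho_2$ induce actions on $L$. We record the properties we need.
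\begin{enumerate}[(L1)]
\item Distinct marked vertices are at distance at least $5$. In particular, every edge has an unmarked endpoint, and each $\sigma_u$ is a full subcomplex.
\item For $u\ne v$, the intersection $\sigma_u\cap\sigma_v$ is a pair of non-adjacent vertices if $u$ and $v$ are adjacent, and is empty otherwise.
\item Each edge lies in exactly two triangles, and any two triangles of $\sigma_u$ are joined by a chain of triangles meeting along edges.
\item $L$ is flag, and every $4$-cycle has a diagonal.
\end{enumerate}
For (L4), note that a cycle of length at most $4$ lifts to a cycle in one of the covering surfaces, and from there to the $7$-valent triangulation of the plane.

\subsection{The cube complex $X$}

Let $W$ be the right-angled Coxeter group defined by $L$, and let $D$ be its Davis complex \cite{davis}. This is a CAT$(0)$ cube complex with vertex set $W$, whose cubes of positive dimension are labelled by simplices of $L$. For a vertex $s\in L$, let $Z_s$ be the vertex or edge of $Z$ spanned by $\{\pi(u)\mid s\in\sigma_u\}$. It is a vertex unless $s$ is marked.

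Define $X\subset D\times Z$ to be the union of the cubes $d\times c$ such that $c\subset Z_s$ for every $s$ in the label of $d$. In particular, $X$ contains $\{w\}\times Z$ for every $w\in W$. For $i=1,2$ the group
$$\Lambda_i=W\rtimes_{\rho_i}\G$$
acts diagonally on $D\times Z$ and preserves $X$. The complex $X$ is locally finite, and $\Lambda_i$ acts freely on its vertices with finitely many orbits. So both actions are proper and cocompact.

\begin{lemma}\label{l:cat0}
$X$ is a hyperbolic CAT$(0)$ cube complex of dimension $3$.
\end{lemma}

\begin{proof}
Collapse each contractible subcomplex $\{w\}\times Z$ to a point. The $2$-skeleton of the result is that of $D$, with some edges thickened to bigons. So $X$ is simply connected.

Let $L_z$ be the finite full subcomplex of $L$ spanned by $\{s\mid z\in Z_s\}$. The link of $(w,z)$ consists of $L_z$, the link of $z$ in $Z$, and one extra edge for each $s\in L_z$ such that $Z_s$ is an edge. This extra edge joins $s$ to the direction of $Z_s$. The extra edges start at distinct marked vertices, so by (L1) they lie on no cycle of length at most $4$. Hence the link is flag, and $X$ is CAT$(0)$ of dimension $3$.

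A CAT$(0)$ cube complex is hyperbolic if and only if there is a bound on the size of the square grids that embed isometrically in its $1$-skeleton \cite[Theorem 3.1]{genevois}. At an interior vertex of such a grid, the four edges form a $4$-cycle in the link, so they all lie in the direction of $D$ or all in the direction of $Z$. It follows that the whole grid lies in a copy of $Z$ or in a copy of the Davis complex of some $L_z$. These complexes have finitely many isomorphism types, and they are hyperbolic: the first by construction, and the others by (L4) and Moussong's criterion \cite[Chapter 12]{davis}. So the grids have bounded size.
\end{proof}

By Agol's theorem \cite{agol}, each $\Lambda_i$ has a torsion-free subgroup of finite index such that the quotient of $X$ by this subgroup is a compact special cube complex. It remains to show that $\Lambda_1$ and $\Lambda_2$ are not abstractly commensurable.

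\subsection{Final step in the proof of Theorem \ref{t:special}}

Let $W_u<W$ and $D_u\subset D$ be the Coxeter group and Davis complex of $\sigma_u$. A \emph{sheet of type $u$} is a subcomplex $wD_u\times\{\pi(u)\}$ of $X$. Every $3$-cube lies in exactly one sheet. Since $\G$ acts freely on $N$, the stabiliser of this sheet in either $\Lambda_i$ is $wW_uw^{-1}$, which acts cocompactly on it. Call two distinct sheets \emph{linked} if their stabilisers have infinite intersection.

\begin{lemma}\label{l:linked}
The stabilisers of distinct sheets have finite or two-ended intersection. Linked sheets have adjacent types. If $u$ and $v$ are adjacent, then $D_u\times\{\pi(u)\}$ and $D_v\times\{\pi(v)\}$ are linked.
\end{lemma}

\begin{proof}
Up to conjugacy, the intersection is $W_u\cap wW_vw^{-1}$, where $w$ is shortest in $W_uwW_v$. By the standard description of intersections of parabolic subgroups (see \cite[Section 5.3]{davis}), it is generated by the vertices of $\sigma_u\cap\sigma_v$ that commute with every letter of $w$. For $u\ne v$, the assertions follow from (L2). If $u=v$ then $w\ne1$, and its first letter $s$ lies outside $\sigma_u$. Any neighbour of $s$ in $\sigma_u$ is marked, so by (L1) there is at most one, and the intersection is finite.
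\end{proof}

\begin{lemma}\label{l:homology}
A torsion-free subgroup $H<\Lambda_i$ has $H_3(H;\Z/2)\ne0$ if and only if it contains a finite-index subgroup of the stabiliser of a sheet.
\end{lemma}

\begin{proof}
As $X$ is contractible and $3$-dimensional, $H_3(H;\Z/2)$ is the group of finite $3$-cycles in $H\backslash X$. These lift to the $H$-invariant $3$-cycles in $X$ that contain finitely many orbits of cubes. By (L3), each square of a sheet lies in exactly two $3$-cubes, and any two $3$-cubes of a sheet are joined by a chain of $3$-cubes meeting along squares. So the possibly infinite $3$-cycles of $X$ are exactly the unions of sheets. Hence $H_3(H;\Z/2)\ne0$ if and only if the stabiliser in $H$ of some sheet acts cocompactly on that sheet.
\end{proof}

Suppose now that $\alpha:H_1\to H_2$ is an isomorphism between finite-index subgroups $H_i<\Lambda_i$, which we may assume are torsion-free.

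\begin{claim}
For each sheet $P$ there is a unique sheet $\alpha_*P$ such that $\alpha(\Stab_{H_1}P)$ is commensurable to $\Stab_{H_2}(\alpha_*P)$.
\end{claim}

By Lemma \ref{l:homology}, $\alpha(\Stab_{H_1}P)$ contains a finite-index subgroup $J$ of the stabiliser of a sheet $P'$. By the same lemma, $\alpha^{-1}(J)<\Stab_{H_1}P$ contains a finite-index subgroup of the stabiliser of a sheet $P''$. This subgroup has non-zero $H_3$, so it is not cyclic, and Lemma \ref{l:linked} gives $P''=P$. Thus $\alpha^{-1}(J)$ has finite index in $\Stab_{H_1}P$, and we put $\alpha_*P=P'$. Uniqueness also follows from Lemma \ref{l:linked}. This proves the claim.

Applying the claim to $\alpha^{-1}$ as well, we see that $\alpha_*$ is an $\alpha$-equivariant permutation of the sheets, and that two sheets are linked if and only if their images are.

Take a $\rho_1(\G)$-invariant $3$-colouring of $N$ and give each sheet the colour of its type. This assignment is $\Lambda_1$-invariant, and by Lemma \ref{l:linked} it gives different colours to linked sheets. Transporting it by $\alpha_*$, we obtain an $H_2$-invariant assignment with the same property. Now give each $u\in V(N)$ the new colour of the sheet $D_u\times\{\pi(u)\}$. By Lemma \ref{l:linked} this is a $3$-colouring of $N$, and it is invariant under $\rho_2(\G\cap H_2)$. As $\G\cap H_2$ has finite index in $\G$, this contradicts Proposition \ref{p:colour}(2). \qed

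\begin{thebibliography}{99}\small

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18, 1045--1087, 2013.

\bibitem{BK} H. Bass and R. Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. 3, 843--902, 1990.

\bibitem{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35, 85--101, 1992.

\bibitem{bowditch} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180, 145--186, 1998.

\bibitem{BS} M. R. Bridson and S. Shepherd, \emph{Leighton's Theorem: extensions, limitations, and quasitrees}, Algebr. Geom. Topol. 22, 881--917, 2022; arXiv:2009.04305.

\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92, 151--194, 2000.

\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12, 389--410, 1992.

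\bibitem{CM} M. Carrasco and J. M. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227, 795--854, 2022.

\bibitem{CJ} A. Casson and D. Jungreis, \emph{Convergence groups and Seifert fibered 3-manifolds}, Invent. Math. 118, 441--456, 1994.

\bibitem{davis} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem{DK} N. S. Dergacheva and A. A. Klyachko, \emph{Small non-Leighton two-complexes}, arXiv:2108.01398.

\bibitem{dunwoody} M. J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81, 449--457, 1985.

\bibitem{forester} M. Forester, \emph{Incommensurable lattices in Baumslag--Solitar complexes}, J. Lond. Math. Soc. 109, 2024.

\bibitem{gabai} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136, 447--510, 1992.

\bibitem{GJS} M. R. Garey, D. S. Johnson and L. Stockmeyer, \emph{Some simplified NP-complete graph problems}, Theoret. Comput. Sci. 1, 237--267, 1976.

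\bibitem{genevois} A. Genevois, \emph{Hyperbolicities in CAT$(0)$ cube complexes}, Enseign. Math. 65, 33--100, 2019.

\bibitem{GL} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395, 2017.

\bibitem{haglund} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6, 949--1024, 2006.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17, 1551--1620, 2008.

\bibitem{kitchens} B. Kitchens, \emph{Expansive dynamics on zero-dimensional groups}, Ergodic Theory Dynam. Systems 7, 249--261, 1987.

\bibitem{KM} B. Kr\"on and R. G. M\"oller, \emph{Analogues of Cayley graphs for topological groups}, Math. Z. 258, 637--675, 2008.

\bibitem{ledrappier} F. Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris 287, A561--A563, 1978.

\bibitem{leighton} F. T. Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33, 231--238, 1982.

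\bibitem{MSSW} A. Margolis, S. Shepherd, E. Stark and D. J. Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem{nonRF} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, github.com/openai/math, 2026.

\bibitem{twogen} S. Shepherd, \emph{Two generalisations of Leighton's theorem} (with an appendix by G. Gardam and D. J. Woodhouse), Groups Geom. Dyn. 16, 743--778, 2022.

\bibitem{shep-build} S. Shepherd, \emph{Commensurability of lattices in right-angled buildings}, Adv. Math. 441, 2024.

\bibitem{ShW} S. Shepherd and D. J. Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, arXiv:2007.10034.

\bibitem{StW} E. Stark and D. J. Woodhouse, \emph{Action rigidity for free products of hyperbolic manifold groups}, arXiv:1910.09609.

\bibitem{TW} C. Thomassen and W. Woess, \emph{Vertex-transitive graphs and accessibility}, J. Combin. Theory Ser. B 58, 248--268, 1993.

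\bibitem{tits} J. Tits, \emph{Sur le groupe des automorphismes d'un arbre}, in Essays on Topology and Related Topics, 188--211, Springer, 1970.

\bibitem{tukia} P. Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. 391, 1--54, 1988.

\bibitem{wise-thesis} D. T. Wise, \emph{Non-positively curved squared complexes, aperiodic tilings, and non-residually finite groups}, PhD thesis, Princeton University, 1996.

\bibitem{wise-rips} D. T. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. 126, 957--964, 1998.

\bibitem{wise-book} D. T. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Studies 209, Princeton Univ. Press, 2021.

\bibitem{fins} D. J. Woodhouse, \emph{Revisiting Leighton's theorem with the Haar measure}, Math. Proc. Cambridge Philos. Soc. 170, 615--623, 2021.

\bibitem{regular} D. J. Woodhouse, \emph{Leighton's Theorem and regular cube complexes}, arXiv:2109.03295.

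\end{thebibliography}
\end{document}
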